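# Distributed edge coloring with Δ + polylog n colors in polylog n rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic LOCAL algorithm that edge-colors every $n$-vertex simple graph of maximum degree $\Delta$ with $\Delta+\operatorname{polylog} n$ colors in $\operatorname{polylog} n$ rounds. Neither the excess over $\Delta$ nor the number of rounds depends on $\Delta$. For unrestricted degree, the smallest palette previously known in polylogarithmic time was $\Delta+\tilde O(\sqrt\Delta)$, even with randomization. Our algorithm replaces the independent choices of the nibble method by vector balancing.

## 1. Introduction

We work in the LOCAL model. Vertices have unique $O(\log n)$-bit identifiers and know $n$ and $\Delta$. Message sizes and local computation are unrestricted. All graphs are simple, so $\Delta+1$ colors suffice for a proper edge coloring by Vizing's theorem. We ask how close to this bound one can get in $\operatorname{polylog} n$ rounds.

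### Previous results

Ghaffari and Su [GS17] obtained $(2+o(1))\Delta$ colors deterministically. Later work reduced the palette as follows.

| Colors | Rounds | Source |
|---|---|---|
| $2\Delta-1$ | $\operatorname{polylog} n$ | [FGK17] |
| $(1+\epsilon)\Delta$, if $\Delta\ge C\epsilon^{-1}\log(1/\epsilon)\log n$ | $\operatorname{poly}(1/\epsilon,\log n)$ | [GKMU18] |
| $\Delta+\tilde O(\sqrt\Delta)$ | $\operatorname{polylog} n$ | [CHLPU20] |
| $\Delta+O(\log n\log(2+\Delta/\log n))$ | $\operatorname{poly}(\Delta,\log n)$ | [GKMU18] |
| $\Delta+1$ | $\operatorname{poly}(\Delta,\log n)$ | [Ber22, Chr23, BD25, BNN26] |
| $\Delta+\operatorname{polylog} n$ | $\operatorname{polylog} n$ | **this paper** |

The algorithm of Chang, He, Li, Pettie and Uitto [CHLPU20] is randomized, and can be made deterministic by [GHK18, RG20]. Both [CHLPU20] and [GKMU18] describe $\Delta+\sqrt\Delta$ as a natural barrier for the randomized approach.

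To our knowledge, all earlier algorithms below this barrier have round bounds at least polynomial in $\Delta$, even on bipartite graphs. The recent bipartite $(\Delta+1)$-coloring algorithm of [BBN26] takes $f(\Delta)\log n$ rounds, and that paper asks for a better dependence on $\Delta$. Other recent work [BMV26, MNS26] improves the running time for palettes of size $\Delta+\Omega(\Delta)$.

### New result

**Theorem 1.** There is a deterministic LOCAL algorithm that properly edge-colors every graph with $\Delta+O(\log^{85}n)$ colors in $\operatorname{polylog} n$ rounds.

For $\Delta=n^{\Omega(1)}$, the excess drops from polynomial to polylogarithmic. The square root can also be replaced by any fixed power, for all degrees.

**Corollary 2.** For every fixed $\eta>0$, a $(\Delta+\lceil\Delta^\eta\rceil)$-edge coloring can be computed deterministically in $\operatorname{polylog} n$ rounds.

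*Proof.* Use Theorem 1 if its excess is at most $\Delta^\eta$. Otherwise $\Delta\le\operatorname{polylog} n$, and we use Bernshteyn's deterministic $(\Delta+1)$-edge-coloring algorithm, which takes $\operatorname{poly}(\Delta,\log n)$ rounds [Ber22]. ∎

We have not optimized the exponents. Whether $\Delta+1$ colors can be reached in $\operatorname{polylog} n$ rounds remains open.

### Idea of the proof

In a $\Delta$-regular graph we construct $\Delta/\operatorname{polylog} n$ edge-disjoint matchings such that each vertex is missed by only $\operatorname{polylog} n$ of them. Repeating this proves Theorem 1.

Each matching starts as a fractional matching. Its edges are divided into levels of geometrically decreasing weight, and each vertex keeps an unused reserve of $\operatorname{polylog} n/\Delta$. We round the levels in order.

Rounding initially disturbs the load of a vertex by about $1/\sqrt\Delta$, far more than its reserve. We cancel this error exactly by adjusting the vertex's edges in the next level. The error passes to its neighbors, who do the same, until it reaches the reserves.

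After one such transfer, the error is the rounding noise multiplied by *two* averaging matrices. Their rows and columns have Euclidean norm about $1/\sqrt\Delta$, so their product has factorization norm about $1/\Delta$. Vector balancing therefore lets us round so that the transferred error is only $\operatorname{polylog} n/\Delta$, which the reserves can absorb.

Several ingredients are borrowed:

- rounding in small portions and reweighting come from the nibble method (see [DGP98]);
- the use of Banaszczyk's theorem through a factorization norm follows [Lar14, MNT20];
- the halving argument in Lemma 3 follows [LSV86];
- Lemma 4 uses conditional expectations in the manner of [GHK18].

## 2. Preliminaries

Put $N=n^{10}$ and $\ell=\lceil\log_2N\rceil$. Every network below has at most $2n^2$ vertices. We write $x=y\pm z$ for $|x-y|\le z$. Theorem 1 relies on two published results.

**Network decomposition** ([RG20], applied to a power of the network). For any $\rho\ge1$, the following can be computed deterministically in $\rho\operatorname{polylog} n$ rounds. The vertices are partitioned into $O(\log n)$ groups, and each group into clusters. Vertices of one cluster are within distance $\rho\operatorname{polylog} n$. Distinct clusters of one group are at distance greater than $\rho$.

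As a consequence, consider an auxiliary graph of maximum degree $d$ whose adjacent vertices are hosted within distance $\rho$ in the network. It can be properly $(d+1)$-colored in $\rho\operatorname{polylog} n$ rounds, by coloring greedily one group at a time.

**Banaszczyk's theorem** [Ban98]. If the vectors $v_i\in\mathbb R^m$ have Euclidean norm at most 1, and the convex body $K$ has standard Gaussian measure at least $1/2$, then $\sum_i\sigma_iv_i\in5K$ for some signs $\sigma_i$.

Take for $K$ an intersection of slabs with a large ball. It follows that, for any collection of at most $N$ vectors $b_w$ of norm at most 1, some signs satisfy

$$\Big|\Big\langle b_w,\sum_i\sigma_iv_i\Big\rangle\Big|\le5\sqrt{2\ln(8N)}\quad\text{for all }w.\tag{1}$$

**The factorization norm.** Let $\operatorname{row}(A)$ and $\operatorname{col}(A)$ be the largest Euclidean norm of a row and of a column of $A$. Define

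$$\gamma(A)=\min_{A=BC}\operatorname{row}(B)\operatorname{col}(C).$$

This is the standard norm $\gamma_2$. We use the following elementary properties.

- $\max_{w,o}|A_{wo}|\le\gamma(A)\le\min\{\operatorname{row}(A),\operatorname{col}(A)\}$.
- $\gamma$ is subadditive under sums, and hence under stacking matrices on top of each other.
- Multiplying the rows by scalars of absolute value at most $s$ multiplies $\gamma$ by at most $s$.
- If every column of $Z$ has $\ell_1$-norm at most $s$, then $\gamma(AZ)\le s\gamma(A)$.

## 3. Two rounding lemmas

A *choice problem* has a set of *agents*. Each agent has its own finite set of *options* and a probability distribution on them. Let $\mu$ be the vector of all these probabilities. There is also a matrix $A$ whose columns are indexed by the options. Its rows are called *tests*.

Agents and tests are hosted at vertices. The host of an agent knows its distribution and its columns of $A$. The problem has *range* $\rho$ if $A_{wo}\ne0$ implies that test $w$ is within distance $\rho$ of the agent owning $o$. A choice of options is identified with its indicator vector $X$. All data in our applications are rational.

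**Lemma 3.** There is an integer $L=\Theta(\ell^{3/2})$ with the following property. For any choice problem of range $\rho$ with at most $N$ tests, one can deterministically choose one option per agent, in $\rho\operatorname{polylog} n$ rounds, so that

$$\|A(X-\mu)\|_\infty\le L\gamma(A).$$

*Proof.* We first show that a choice with error $O(\sqrt\ell)\gamma(A)$ exists. Write $A_{wo}=\langle b_w,c_o\rangle$ with $\|b_w\|\le1$ and $\|c_o\|\le\gamma(A)$.

Suppose each distribution is uniform on a list of $2^t$ options, with repetitions allowed. Pair up the entries of every list and keep one entry from each pair. This changes $\sum_o\mu_oc_o$ by a signed sum of vectors $2^{-t}(c_o-c_{o'})$, one for each pair. By (1), we can choose the entries so that each test changes by $O(2^{-t}\sqrt\ell)\gamma(A)$.

Repeat until every list has length one. The errors form a geometric series. General distributions follow by taking limits, since there are only finitely many choices $X$.

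Now compute a network decomposition with separation $2\rho$. Each cluster uses exhaustive search to choose options for its agents that minimize the $\ell_\infty$-norm of their contribution to $A(X-\mu)$. Deleting columns does not increase $\gamma$, so this contribution is $O(\sqrt\ell)\gamma(A)$. Each test receives a contribution from at most one cluster in each of the $O(\ell)$ groups. ∎

Set

$$d=9L,\qquad k=8d^3\ell,\qquad L'=3k(d+1)^3L.$$

**Lemma 4.** Consider a choice problem of range $\rho$ with $\gamma(A)\le1$. Suppose each option uses at most three *resources*, hosted within distance $\rho$ of its agent. Suppose every resource has *demand*

$$\sum_{o\text{ using it}}\mu_o\le1/k,$$

and there are at most $N$ agents, tests and resources in total. Then in $\rho\operatorname{polylog} n$ rounds one can deterministically choose **at most** one option per agent so that no resource is used twice and

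$$\|A(X-\mu)\|_\infty\le L'.$$

*Proof.* **Step 1: sparsification.** Make $k$ copies of every agent, called its *slots*. Use Lemma 3 to assign an option to each slot. The tests are the rows of $A$ and, for each resource, the number of slots using it. This matrix has norm $\gamma\le1+\sqrt3<3$.

Let $\mu'_o$ be the number of slots assigned $o$, divided by $k$. Then

$$\|A(\mu'-\mu)\|_\infty\le3L/k\le1.$$

Each resource is used by at most $1+3L$ slots. Say that two distinct slots *conflict* if their options share a resource. Each slot conflicts with at most $9L=d$ others.

**Step 2: a random experiment with equal marginals.** Mark each slot independently with probability $1/(2d)$. A slot is *good* if it is marked and no conflicting slot is marked. This has probability at least $1/(4d)$. Good slots never conflict.

Any set $J$ of slots contains at least $|J|/(d^2+1)$ slots whose closed neighborhoods in the conflict graph are disjoint. These slots are good independently. Put $\pi=(1-1/N)/k$. For $|J|\le k$,

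$$\Pr[J\text{ contains a good slot}]\ge1-e^{-|J|/(8d^3)}\ge\pi|J|.\tag{2}$$

The last inequality follows from concavity and $e^{-\ell}\le1/N$.

Fix an agent and consider the following transportation problem. Each subset $S$ of its slots has supply equal to the probability that $S$ is exactly its set of good slots. The set $S$ may ship to its own members, and each slot must receive $\pi$. Inequality (2) is Hall's condition, so a solution exists by the max-flow min-cut theorem. Fix one.

When the agent's set of good slots is $S$, let $y_s$ be the fraction of the supply of $S$ shipped to slot $s$. Then $y_s$ is a function of the marks, vanishes unless $s$ is good, and has expectation $\pi$. The values $y_s$ of one agent sum to at most 1.

Regard $y$ as a vector on options by adding the entries of slots with the same option. Then $\mathbb Ey=(1-1/N)\mu'$. The entries of $A$ have absolute value at most 1 and there are at most $N$ agents, so

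$$\|A(\mathbb Ey-\mu')\|_\infty\le1.$$

**Step 3: fixing the marks.** Say that the mark of $s$ *influences* an agent if $s$ equals or conflicts with one of its slots. Each mark influences at most $d+1$ agents, and each agent is influenced by at most $k(d+1)$ marks. Greedy coloring therefore partitions the marks into $k(d+1)^2$ sets such that no two marks in a set influence a common agent. We fix these sets one at a time.

Let $\bar y$ be the expectation of $y$ given the marks already fixed. For a mark $s$ in the current set and $t\in\{0,1\}$, let $Z_{s,t}$ be the change in $\bar y$ caused by also fixing that mark to $t$. This vector has mean zero over $t$ and $\ell_1$-norm at most $2(d+1)$.

No agent is influenced by two marks of the set. Hence fixing the entire set to values $(t_s)$ changes $\bar y$ by exactly $\sum_sZ_{s,t_s}$. Apply Lemma 3 with the marks as agents and with matrix $AZ$, where $Z$ has columns $Z_{s,t}$. The range is $O(\rho)$, and each coordinate of $A\bar y$ changes by at most $2(d+1)L$.

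**Step 4: the final choice.** Now $y$ is fixed. Give each agent its good slots as options, with probabilities $y_s$, and give the remaining probability to choosing nothing. Apply Lemma 3 once more. No resource is used twice, and the total error is at most

$$2+2k(d+1)^3L+L\le L'.\qquad∎$$

## 4. Many nearly perfect matchings

For a sufficiently large absolute integer constant $C_0$, set

$$q=8k,\qquad R=\ell q^2,\qquad\varepsilon=\frac1{16R},\qquad\kappa=\Big(\frac{\varepsilon}{C_0\ell qL'}\Big)^2,\qquad Q=\frac R\kappa.$$

Thus $q=\Theta(\ell^{5.5})$, $L'=\Theta(\ell^{11.5})$, $R=\Theta(\ell^{12})$ and $Q=\Theta(\ell^{72})$. Also $q\ge16$.

**Proposition 5.** Let $G$ be $\Delta$-regular with at most $2n^2$ vertices, where $2Q\le\Delta<n$, and let $r=\lfloor\Delta/R\rfloor$. In $\operatorname{polylog} n$ rounds one can deterministically find edge-disjoint matchings $M_1,\dots,M_r$ such that every vertex is covered by all but at most $2Q$ of them.

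The proof occupies this section. Put $h=\lfloor\log_2(\Delta/Q)\rfloor$. Then

$$1\le h\le\ell,\qquad\frac{\Delta}{2Q}\le2^h\le\frac\Delta Q,\qquad\frac{2^h}r\le2\kappa.\tag{3}$$

### 4.1 Classes, levels and batches

First partition the vertices into $q$ *classes*. Apply Lemma 3 with the vertices as agents, uniform distributions on $[q]$, and the tests $\deg_c(v)$, the number of neighbors of $v$ in class $c$. The columns have norm $\sqrt\Delta$, so

$$\deg_c(v)=\Delta/q\pm L\sqrt\Delta=(1\pm\varepsilon)\Delta/q.\tag{4}$$

Edges inside a class have *level* 0. Assign every other edge a level in $[h]$ by Lemma 3, again with uniform distributions. The tests are $\deg_{c,j}(v)$, the number of level-$j$ edges from $v$ to a class $c$ other than its own. The columns have norm $\sqrt2$, so

$$\deg_{c,j}(v)=\deg_c(v)/h\pm2L.\tag{5}$$

A *batch* consists either of all edges inside one class, or of all edges of one level between two given classes. It *touches* that class or those two classes. The batches partition the edges. For a batch $b$ of level $j$, define

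$$\lambda_b=\frac{2^{-j}}q,\qquad w_b=\begin{cases}1/\Delta&j=0,\\h2^{-j}/\Delta&j\ge1.\end{cases}$$

In both cases $w_b\le hq\lambda_b/\Delta$. We use the symbol $*$ for the reserve, and put $\lambda_*=2^{-h}(q-1)/q$.

### 4.2 The state and its invariants

A *node* is a pair $a=(v,z)$ with $z\in[r]$. It represents the vertex $v$ in the matching $M_z$, and is hosted at $v$. Its *ports* are the symbol $*$ and the batches touching its class. A node is live or dead, and each port of a live node is open or closed.

Let $vv'$ be an edge of batch $b$. There is a *link* between $(v,z)$ and $(v',z)$ as long as both nodes are live and have port $b$ open. Since $G$ is simple, two nodes are joined by at most one link.

We maintain three kinds of positive numbers:

- a weight $x(aa')$ for each link;
- a reserve $x_*(a)$ for each live node with port $*$ open;
- a scale $\alpha(a)$ for each live node.

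For a batch $b$, the *load* $x_b(a)$ is the total weight of the links of batch $b$ at $a$.

We process the batches one at a time, in a fixed order of nondecreasing level. While level $j$ is processed, every live node is of one of two kinds.

- An *ordinary* node has port $*$ and all its ports of level greater than $j$ open. Its ports of level less than $j$ are closed.
- A *requester* has exactly one open port, the current batch.

A batch of level 0 takes one step and every other batch takes two. The number of steps is therefore $q+hq(q-1)\le R$. After $t$ steps, with $\delta=4\varepsilon(t+1)$, the following invariants will hold.

- **(I1)** For every live $a$, the sum of $x_b(a)$ over its open ports, including $*$ if open, is 1.
- **(I2)** For every open port $b$ of a live $a$, $\;e^{-\delta}\alpha(a)\lambda_b\le x_b(a)\le e^\delta\alpha(a)\lambda_b$.
- **(I3)** For every link $aa'$ of batch $b$, $\;x(aa')\le e^\delta\alpha(a)\alpha(a')w_b$.
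- **(I4)** At every vertex, the scales of the ordinary nodes sum to at most $(1+\varepsilon t)r$.

Throughout, $e^\delta\le2$ and $1+\varepsilon t\le2$.

**Initialization.** All nodes are ordinary, with all ports open and scale 1. Links of batch $b$ have weight $w_b$. The reserves are defined by (I1). Invariants (I3) and (I4) are immediate.

By (4) and (5), every batch port satisfies

$$x_b(a)=(1\pm\varepsilon\pm2Lhq/\Delta)\lambda_b=(1\pm2\varepsilon)\lambda_b.$$

For a node $a$ at $v$, regularity and (5) give

$$x_*(a)=2^{-h}\sum_{c\ne\operatorname{class}(v)}\frac{\deg_c(v)}\Delta\pm\frac{2Lhq}\Delta=(1\pm2\varepsilon)\lambda_*.$$

Here we used (4), $\lambda_*\ge Q/(2\Delta)$ and $4Lhq/Q\le\varepsilon$. Thus (I2) holds.

**Consequences during level $j$.** For an ordinary node, the values $\lambda_b$ of port $*$ and of the ports above level $j$ sum to $2^{-j}(q-1)/q$. Its ports of level $j$ add at most $2^{-j}$. Hence (I1) and (I2) give

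$$2^{j-2}\le\alpha(a)\le2^{j+2}\quad\text{for ordinary }a.\tag{6}$$

A requester has scale at most $2q2^j$, again by (I1) and (I2). Therefore

$$\alpha(a)\le2q2^j\quad\text{for every live }a.\tag{7}$$

Put $\kappa_j=2^{j-h}\kappa\le\kappa$. For a link $aa'$ of batch $b$ between ordinary nodes, (I2), (I3), (6) and (3) give

$$\frac{x(aa')}{x_b(a)}\le\frac{4\alpha(a')w_b}{\lambda_b}\le\frac{16hq2^j}\Delta\le\kappa_j.\tag{8}$$

### 4.3 One step

Let $\beta$ be the current batch and $j$ its level. Each step has an *active class*.

- If $j=0$, we perform a *matching step*. The active class is the class of $\beta$.
- If $\beta$ joins classes $c_1<c_2$, we perform a *request step* with $c_1$ active, and then a *matching step* with $c_2$ active.

Let $U$ be the set of live nodes in the active class. At the start of the step, they are all ordinary and have port $\beta$ open. Let $W$ be the set of ordinary nodes outside the active class. In all formulas below, weights and scales are those at the start of the step.

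For $u\in U$, put $p_u=x_\beta(u)$. By (I2) and (6),

$$\frac1{8q}\le p_u\le\frac8q=\frac1k.\tag{9}$$

The step determines a vector $Y\in\{0,1\}^U$. Section 4.5 explains how the choices are made. Their effects are as follows.

1. **In a request step,** each $u$ with $Y_u=1$ becomes a requester. It closes all ports except $\beta$. Its scale and the weights of its links in $\beta$ are multiplied by $1/p_u$.
2. **In a matching step,** we select links of $\beta$, no two of which share a node or an underlying edge. A selected link between $(v,z)$ and $(v',z)$ adds $vv'$ to $M_z$. We set $Y_u=1$ exactly when $u$ is covered by a selected link. These nodes die. All requesters also die, and those not covered are said to *fail*.
3. **In either step,** each $u$ with $Y_u=0$ closes port $\beta$. Its scale, its reserve and the weights of its remaining links are multiplied by $1/(1-p_u)$.

No surviving link has both ends in $U$. Indeed, such links have level 0, and they disappear in the level-0 step of that class. The rescaling is therefore unambiguous.

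Put $\xi_u=Y_u-p_u$. A link of batch $b$ between $a\in W$ and $u\in U$ has its weight multiplied by $1+\theta_b(u)\xi_u$, where

$$\theta_\beta(u)=\frac1{p_u},\qquad\theta_b(u)=-\frac1{1-p_u}\quad(b\ne\beta).$$

A factor of zero means that the link disappears. The case $b=\beta$ occurs only in a request step. Rules 1–3 change no other link at $W$.

For $j\le i\le h$, define a $W\times U$ matrix $D_i$. Set $D_i(a,u)=\theta_b(u)x(au)$ if $au$ is a link in a batch $b$ of level $i$, and $D_i(a,u)=0$ otherwise. Then $(D_i\xi)(a)$ is the change in the total level-$i$ weight at $a$. If row $a$ of $D_i$ is nonzero, all its links lie in one batch, which we denote by $b(a,i)$.

**Repair.** We now restore (I1) on $W$. For $j<i\le h$, let $H_i$ be the set of level-$i$ links with both ends in $W$. Let $m_i(a)$ be their total weight at $a$. This is the sum of the loads of the $q-2$ level-$i$ ports of $a$ that do not touch the active class. Also put $m_{h+1}(a)=x_*(a)$. By (I2) and (6),

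$$\begin{aligned}m_i(a)&\ge\alpha(a)2^{-i-2}\ge2^{j-i-4}&&(j<i\le h+1),\\m_i(a)&\le2^{j-i+3}&&(j<i\le h).\end{aligned}\tag{10}$$

Define a $W\times W$ matrix $P_i$ by $P_i(a,a')=x(aa')/m_i(a')$ for $aa'\in H_i$, and zero otherwise. Its columns sum to 1. Set

$$E_j=D_j,\qquad E_i=D_i-P_iE_{i-1}\quad(j<i\le h),\qquad f_i=E_i\xi.$$

The repair multiplies the weight of every link $aa'\in H_i$ by

$$1-\frac{f_{i-1}(a)}{m_i(a)}-\frac{f_{i-1}(a')}{m_i(a')},\tag{11}$$

and subtracts $f_h(a)$ from the reserve of every $a\in W$. This completes the step.

**Tests.** Let $F$ be the matrix for which $F\xi$ lists the following linear forms.

- **(T1)** $(D_i\xi)(a)/x_{b(a,i)}(a)$, for $j\le i\le h$ and each nonzero row $a$ of $D_i$.
- **(T2)** $f_i(a)/m_{i+1}(a)$, for $j\le i\le h$ and $a\in W$.
- **(T3)** $\dfrac1r\displaystyle\sum_{u\in U\text{ at }v}\frac{\alpha(u)\xi_u}{1-p_u}$, for each vertex $v$ of the active class.

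**Lemma 6.** If $\|F\xi\|_\infty\le\varepsilon$, the step preserves the invariants.

*Proof.* At a surviving node of $U$, the scale, the remaining link weights and any remaining reserve are multiplied by the same factor. That factor makes the total equal to 1. The repair does not touch these quantities, and scales in $W$ do not change. Hence (I1) and (I2) hold at these nodes, and (I3) holds for their links.

Let $a\in W$. Its total level-$j$ weight changes by $f_j(a)$. For $i>j$, its total level-$i$ weight changes by

$$(D_i\xi)(a)-f_{i-1}(a)-(P_if_{i-1})(a)=f_i(a)-f_{i-1}(a).$$

These changes sum to $f_h(a)$, which is subtracted from the reserve. This proves (I1).

By (T1), the load of each open port of $a$ touching the active class changes by a factor $1\pm\varepsilon$. By (T2), the factors (11) are $1\pm2\varepsilon$, and the reserve changes by a factor $1\pm\varepsilon$. Everything else is unchanged. Since $[1-2\varepsilon,1+2\varepsilon]\subseteq[e^{-4\varepsilon},e^{4\varepsilon}]$, positivity, (I2) and (I3) follow.

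Finally, at a vertex $v$ of the active class, the new sum of ordinary scales is

$$\sum_{u\in U\text{ at }v}\alpha(u)\frac{1-Y_u}{1-p_u}=\sum_{u\in U\text{ at }v}\alpha(u)-\sum_{u\in U\text{ at }v}\frac{\alpha(u)\xi_u}{1-p_u}.$$

By (T3), it has increased by at most $\varepsilon r$. At other vertices it is unchanged. This proves (I4). ∎

### 4.4 The key estimate

**Lemma 7.** If the invariants hold at the start of a step, then $\gamma(F)\le\varepsilon/(4L')$.

*Proof.* **Tests (T1).** Fix $i$ and a nonzero row $a$ of $D_i$. Over the links of that row, the numbers $x(au)/x_{b(a,i)}(a)$ sum to 1. Each is at most $\kappa$, by (8). Also $|\theta_b(u)|\le8q$, by (9). Hence every row of (T1) has Euclidean norm at most $8q\sqrt\kappa$.

**Tests (T2).** Fix $i$. By (I2), (10) and $q\ge16$,

$$x_{b(a,i)}(a)\le2\alpha(a)2^{-i}/q\le m_{i+1}(a).$$

Thus $D_i$, with its rows divided by $m_{i+1}(a)$, also has norm $\gamma\le8q\sqrt\kappa$. It remains to bound $P_iE_{i-1}$ for $i>j$.

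By (8), the entries of $P_i$ lie in $[0,\kappa_j]$. Its column sums are 1. By (10), its row sums are at most $\max_am_i(a)/\min_am_i(a)\le128$. Therefore

$$\operatorname{col}(P_i)\le\sqrt{\kappa_j},\qquad\operatorname{row}(P_i)\le12\sqrt{\kappa_j}.\tag{12}$$

Fix $u\in U$. Invariant (I1) gives $|\theta_b(u)|x_b(u)\le1$ for every open batch port $b$, and $\sum_b|\theta_b(u)|x_b(u)\le2$. Together with (8), this shows

$$\|D_s(\cdot,u)\|_\infty\le\kappa_j\quad(j\le s\le h),\qquad\sum_{s=j}^h\|D_s(\cdot,u)\|_1\le2.$$

The matrices $P_s$ do not increase $\ell_1$-norms, so $\|E_s(\cdot,u)\|_1\le2$ for all $s$. Moreover, (12) gives $\|P_sy\|_2\le\sqrt{\kappa_j}\|y\|_1$ for every vector $y$. The recursion for $E_s$ now yields

$$\operatorname{col}(E_s)\le\sqrt{2\kappa_j}+2\sqrt{\kappa_j}\le4\sqrt{\kappa_j}.$$

Consequently,

$$\gamma(P_iE_{i-1})\le\operatorname{row}(P_i)\operatorname{col}(E_{i-1})\le48\kappa_j.$$

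By (10), $m_{i+1}(a)\ge2^{j-h-5}$. After the rows are divided by these numbers, the norm is at most $48\kappa_j2^{h-j+5}=1536\kappa$.

**Tests (T3).** Each column has one nonzero entry. By (6), (9) and (3), it is at most $2^{j+3}/r\le16\kappa$.

Stacking the blocks gives

$$\gamma(F)\le(h+1)(16q\sqrt\kappa+1536\kappa)+16\kappa=O(\ell q\sqrt\kappa)=O\Big(\frac\varepsilon{C_0L'}\Big).$$

The implied constants do not depend on $C_0$, so a sufficiently large $C_0$ proves the lemma. ∎

### 4.5 Making the choices

Column $u$ of $F$ is supported on tests within distance $h+1$ of $u$, and can be computed in $O(h)$ rounds. All the choice problems below therefore have range $O(\ell)$. There are at most $2n^3$ nodes, $n^3$ edges and $n^4$ links, so the size bound $N$ is respected.

**Request step.** Each $u\in U$ is an agent. Its options are $Y_u=1$, with probability $p_u$ and column $F(\cdot,u)$, and $Y_u=0$, with a zero column. Lemmas 3 and 7 give

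$$\|F\xi\|_\infty\le L\gamma(F)\le\varepsilon.$$

**Matching step.** We apply Lemma 4.

- If $j=0$, each link of $\beta$ is an agent. It selects itself with probability equal to its weight. Its other option is empty and uses no resource.
- If $j\ge1$, each requester is an agent. Its options are its links, with their weights as probabilities. These sum to 1 by (I1).

The resources used by a link are its ends in $U$ and its underlying edge. A node $u\in U$ has demand $p_u\le1/k$, by (9). For an edge of $\beta$, apply (I3), then (I4) at an endpoint in the active class and (7) at the other endpoint. This bounds its demand by

$$2\cdot2r\cdot2q2^j\cdot\frac{h2^{-j}}\Delta=\frac{8hqr}\Delta\le\frac8q=\frac1k.$$

Let $Z$ be the matrix whose column for an option indicates the nodes of $U$ that it covers. Its columns have $\ell_1$-norm at most 2, and $Z\mu=p$. Let $S$ be the matrix whose row for a vertex counts the options chosen by requesters at that vertex. Then $\operatorname{col}(S)\le1$.

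Let $A$ be the stack of $(L'/\varepsilon)FZ$ and $S/2$. By Lemma 7, $\gamma(A)\le1/2+1/2=1$.

Lemma 4 selects links that share no node and no underlying edge. With $Y=ZX$, the first block of $A$ gives $\|F\xi\|_\infty\le\varepsilon$. The vector $S\mu$ counts the requesters at each vertex, so the second block shows that at most $2L'$ requesters fail at any vertex.

### 4.6 Proof of Proposition 5

By Lemma 6 and induction, the invariants hold throughout. There are at most $R$ steps, each taking $\operatorname{polylog} n$ rounds.

A node dies when it is covered, so every $M_z$ is a matching. Each edge is considered in only one matching step and is selected at most once in that step. Hence the matchings are edge-disjoint.

Suppose $M_z$ misses a vertex $v$. Then $(v,z)$ either failed or is still live at the end. At most $2RL'\le Q$ nodes at $v$ fail.

The nodes still live are ordinary. By (6) with $j=h$, each has scale at least $2^{h-2}$. By (I4) and (3), their number at $v$ is at most

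$$\frac{8r}{2^h}\le\frac{16Q}R\le Q.$$

Thus at most $2Q$ matchings miss $v$. ∎

## 5. Proof of Theorem 1

We maintain a common upper bound $D$ on the maximum degree of the graph $G'$ of uncolored edges. Initially $D=\Delta$. While $D\ge8RQ$, we perform the following phase.

Form a graph on $V\times\mathbb Z_D\times\{0,1\}$. Place a copy of $G'$ on each set $V\times\{i\}\times\{s\}$. Also join $(v,i,0)$ to $(v,i+t,1)$ for every $0\le t<D-\deg_{G'}(v)$. The resulting graph is simple and $D$-regular, and has at most $2n^2$ vertices. Each vertex $v$ simulates all its copies, with no overhead in rounds.

Apply Proposition 5 to obtain $r=\lfloor D/R\rfloor$ matchings. Removing them leaves maximum degree at most $D-r+2Q$. Restrict the matchings to one fixed copy of $G'$, give them $r$ new colors, and replace $D$ by $D-r+2Q$.

Since $D\ge8RQ$,

$$r-2Q\ge\frac DR-3Q\ge\frac D{2R}.$$

The number of phases is therefore $m=O(R\ell)$.

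Let $D_{\rm end}<8RQ$ be the final bound. Each phase uses exactly $2Q$ more colors than the amount by which it decreases $D$. The phases together use $\Delta-D_{\rm end}+2Qm$ colors.

Color the remaining edges with at most $2D_{\rm end}$ new colors, by greedily coloring their line graph as in Section 2. The total number of colors is at most

$$\Delta+2Qm+8RQ=\Delta+O(RQ\ell)=\Delta+O(\log^{85}n).$$

There are $\operatorname{polylog} n$ phases. Each phase, and the final greedy coloring, takes $\operatorname{polylog} n$ rounds and is deterministic. ∎

## References

- **[Ban98]** W. Banaszczyk. Balancing vectors and Gaussian measures of $n$-dimensional convex bodies. *Random Structures & Algorithms* 12, 1998.
- **[BBN26]** Y. Bourreau, S. Brandt, A. Narayanan. Fast distributed $(\Delta+1)$-edge coloring in bipartite graphs. arXiv:2610.22690.
- **[BD25]** A. Bernshteyn, A. Dhawan. Fast algorithms for Vizing's theorem on bounded degree graphs. *J. Combin. Theory B*, 2025.
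- **[Ber22]** A. Bernshteyn. A fast distributed algorithm for $(\Delta+1)$-edge-coloring. *J. Combin. Theory B*, 2022.
- **[BMV26]** J. Blikstad, Y. Maus, T. de Vos. Deterministic edge coloring with few colors in CONGEST. arXiv:2603.02689.
- **[BNN26]** S. Brandt, A. Narayanan, A. Nolin. A fast deterministic algorithm for $(\Delta+1)$-edge coloring in CONGEST. arXiv:2608.19184.
- **[CHLPU20]** Y.-J. Chang, Q. He, W. Li, S. Pettie, J. Uitto. Distributed edge coloring and a special case of the constructive Lovász local lemma. *ACM Trans. Algorithms* 16, 2020.
- **[Chr23]** A. B. G. Christiansen. The power of multi-step Vizing chains. STOC 2023.
- **[DGP98]** D. Dubhashi, D. Grable, A. Panconesi. Near-optimal, distributed edge colouring via the nibble method. *Theoret. Comput. Sci.*, 1998.
- **[FGK17]** M. Fischer, M. Ghaffari, F. Kuhn. Deterministic distributed edge-coloring via hypergraph maximal matching. FOCS 2017.
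- **[GHK18]** M. Ghaffari, D. Harris, F. Kuhn. On derandomizing local distributed algorithms. FOCS 2018.
- **[GKMU18]** M. Ghaffari, F. Kuhn, Y. Maus, J. Uitto. Deterministic distributed edge-coloring with fewer colors. STOC 2018.
- **[GS17]** M. Ghaffari, H.-H. Su. Distributed degree splitting, edge coloring, and orientations. SODA 2017.
- **[Lar14]** K. G. Larsen. On range searching in the group model and combinatorial discrepancy. *SIAM J. Comput.*, 2014.
- **[LSV86]** L. Lovász, J. Spencer, K. Vesztergombi. Discrepancy of set-systems and matrices. *European J. Combin.*, 1986.
- **[MNS26]** Y. Maus, A. Nolin, F. Schager. Fast deterministic distributed degree splitting. arXiv:2604.00724.
- **[MNT20]** J. Matoušek, A. Nikolov, K. Talwar. Factorization norms and hereditary discrepancy. *Int. Math. Res. Not.*, 2020.
- **[RG20]** V. Rozhoň, M. Ghaffari. Polylogarithmic-time deterministic network decomposition and distributed derandomization. STOC 2020.
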